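\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[The Lifshitz law in every dimension]
{The Lifshitz law at positive temperature in every dimension for the Widom--Rowlinson fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Glauber dynamics of the Widom--Rowlinson fluid, a particle system with finite range interaction, at a fixed low temperature on the coexistence line. In every dimension $d\ge 2$ we prove that a liquid droplet of size $L$ evaporates in a time of order $L^2$, as predicted by motion by mean curvature. The mixing time in a box with empty boundary conditions is of the same order. There are no logarithmic corrections.
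\end{abstract}
\maketitle

\section{Introduction}
\label{sec:1}

In a system without conservation laws, the interface between two coexisting phases is expected to move, on large scales, with normal velocity
\begin{equation}
\label{law}
v=\mu(\tau\kappa+h)\;.
\end{equation}
Here $\kappa$ is the mean curvature, $\tau$ the surface tension, $\mu$ the mobility, and $h$ a weak external force \cite{Sp}. The simplest consequence of \eqref{law} is the \emph{Lifshitz law}: when $h=0$, a droplet of size $L$ disappears in a time of order $L^2$ \cite{Li,FH}. On this time scale, deviations from \eqref{law} should have probability exponentially small in $L^{d-1}$. The expected rate is the integral of $(v-\mu\tau\kappa)^2/4\mu$ over the moving interface, plus the cost of nucleations \cite{KORV}. Bertini, Butt\`a and Pisante \cite{BBP} obtained the first term, along well prepared sequences, for two models with a mean field limit. They also recalled that, for short range interactions at positive temperature, even the typical behavior had not been derived.

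Equation \eqref{law} has been established for Kac potentials of diverging range \cite{DOPT,KS}, for convex effective interface models \cite{FS}, and for the planar Ising model at zero temperature \cite{LST}. At zero temperature, the Lifshitz law is known up to logarithms in all dimensions \cite{CMST,La}. When both the temperature and the range are fixed, a basic difficulty is to show that the mobility does not vanish. The usual test is the mixing time in a box of side $L$ with boundary conditions in a pure phase. For the planar Ising model, the bound $L^{c\log L}$ of \cite{LMST} was recently improved to a polynomial one by Ganguly and Gheissari \cite{GG}. For $d\ge 3$, the best published bound we know of is $\exp(L^{d-2+o(1)})$ \cite{Su}. In the other direction, the logarithmic Sobolev constant is at least of order $L^2$, up to logarithms \cite{BM}. For continuum fluids, the Glauber dynamics has been studied at small activity \cite{BCC}; see also \cite{HJKP}, motivated by metastability in a fixed volume at vanishing temperature.

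We prove the Lifshitz law, in every dimension $d\ge 2$, for a particle system with finite range interaction at a fixed positive temperature. The system is the Widom--Rowlinson fluid \cite{WR}, the standard continuum model with a liquid-vapor transition \cite{Ru}, evolving by births and deaths of particles. Theorem \ref{thm:box} states that a box filled with liquid empties in a time between $cL^2$ and $CL^2$, except with probability exponentially small in $L^{d-1}$, and that the mixing time lies between the same bounds. Theorem \ref{thm:drop} gives the same order for the lifetime of a droplet surrounded by vapor, uniformly in the size of the container.

The upper bounds use a moving Gibbs measure as a barrier. Raising the activity by $h$ makes the Gibbs measure a strict supersolution for the true dynamics. On the other hand, an integration by parts shows that translating a Gibbs measure at speed $v$ amounts to changing the birth rates by $O(v)$. The barrier can therefore be moved at a speed proportional to $h$. The vapor remains stable at scale $L$ for $h$ of order $1/L$, and this gives the time $L^2$. No information on the fluctuations of the interface is needed.

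Several ingredients come from earlier work. Comparison with curved equilibrium interfaces is the method of \cite{CMST,CMT}, and the role of a field of order $1/L$ is familiar from \cite{SS}. The integration by parts is a form of the Yvon--Born--Green equation, and localized translations are used in Mermin--Wagner arguments such as \cite{Ri}. Bounding one derivative of a monotone family by another is in the spirit of \cite{AG}. The reduction of the final relaxation to boxes of polylogarithmic size is close to \cite{GS}. The lower bound combines the forward-backward martingales of \cite{LZ} with a coarse grained droplet volume, as in \cite{BM}. We coarse grain on many scales in order to avoid logarithmic losses.

Our results give the order of magnitude of the velocity in \eqref{law}. We do not prove convergence to mean curvature flow, and we do not identify $\mu$ or the large deviation rate function. The argument uses continuous translations, so it does not cover lattice models. It would be interesting to know whether correctors, similar to those of \cite{BBP}, can make the barriers sharp.

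\section{Glauber dynamics of the Widom--Rowlinson fluid}
\label{sec:2}

In this section we introduce the model and determine the evaporation time in a box. The constants $c,C>0$ depend only on the dimension $d\ge2$ and on the inverse temperature $\beta$, while $C_d$ depends only on $d$. Their values may change from line to line. The integer $L$ is large, and $\eps_L$ denotes any quantity that is $O(L^{-p})$ for every $p$, with constants depending only on $p,d,\beta$. We set
\[
Q_L:=[-L,L]^d\;,\qquad n:=\lceil\log^3L\rceil\;.
\]

\subsection{Microscopic model and its pure phases}
\label{sec:2.1}

A configuration is a finite set $\omega\subset\bb R^d$, of cardinality $\#\omega$. Its \emph{halo} is $H(\omega):=\bigcup_{x\in\omega}B(x)$, where $B(x)$ is the open ball of radius one centered at $x$. Lebesgue measure is denoted by $|\cdot|$. A \emph{profile} is a bounded Borel function $a\ge0$ with bounded support, and $\mc P_a$ is the Poisson law with intensity $a$. Given a bounded Borel set $S$, called the \emph{source}, we define
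\begin{equation}
\label{gibbs}
\pi_{a,S}(\rmd\omega):=\frac1{Z_{a,S}}\,\rme^{-\beta|H(\omega)\setminus S|}\,\mc P_a(\rmd\omega)\;,\qquad \pi_a:=\pi_{a,\emptyset}\;.
\end{equation}
For $a=z\id_\Lambda$, the measure $\pi_a$ is the Widom--Rowlinson model in $\Lambda$ with activity $z$ and empty boundary conditions. The interaction is attractive and has range two. For large $\beta$, a vapor and a liquid phase coexist at $z=\beta$, and the empty boundary conditions select the vapor \cite{Ru,CCK}. A source counts as already covered, so it favors the liquid.

Let
\[
r_S(x,\omega):=\exp\big\{-\beta|B(x)\setminus(H(\omega)\cup S)|\big\}\;,\qquad r:=r_\emptyset\;.
\]
This function is increasing in $\omega$ and in $S$, and takes values in $[r_*,1]$, where $r_*:=\rme^{-\beta|B(0)|}$. If $v_{d-1}$ is the volume of the unit ball of $\bb R^{d-1}$, then $|B(x)\setminus B(y)|\le v_{d-1}|x-y|$. Hence $r_S$ is Lipschitz in $x$ and, uniformly in $\omega$,
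\begin{equation}
\label{lip}
|\nabla_xr_S(x,\omega)|\le\beta v_{d-1}\,r_S(x,\omega)\;.
\end{equation}
The Mecke formula for $\mc P_a$ \cite{LP} gives
\begin{equation}
\label{gnz}
\pi_{a,S}\Big(\sum_{x\in\omega}g(x,\omega\setminus x)\Big)=\int\!\rmd x\;a(x)\,\pi_{a,S}\big(r_S(x,\cdot)g(x,\cdot)\big)\;.
\end{equation}

\subsubsection*{Glauber dynamics}
Let $a$ vanish outside a bounded Borel set $\Lambda$, and write $D_xf(\omega):=f(\omega\cup x)-f(\omega)$. The Glauber dynamics is the Markov process $X_t$ on configurations in $\Lambda$ with generator
\[
\mc L_af(\omega):=\int\!\rmd x\;a(x)r(x,\omega)D_xf(\omega)+\sum_{x\in\omega}[f(\omega\setminus x)-f(\omega)]\;.
\]
We denote its semigroup by $P_t$. By \eqref{gnz}, it is reversible for $\pi_a$, with Dirichlet form $\int\rmd x\,a(x)\pi_a\big(r(x,\cdot)(D_xf)^2\big)$.

The process is constructed by proposing particles at rate $a(x)\rmd x$, accepting them with probability $r$, and giving them independent exponential lifetimes of mean one. Using common proposals, acceptance variables and lifetimes gives the usual monotone coupling \cite{Pr}. We write $\preceq$ for stochastic domination with respect to inclusion. The coupling has the following consequences.
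\begin{itemize}
\item $X_t$ is increasing in $X_0$ and in $a$. In particular, $P_t$ preserves increasing functions.
\item If $a\le a'$ and $S\subset S'$, then $\pi_{a,S}\preceq\pi_{a',S'}\preceq\mc P_{a'}$.
\item $X_t$ is contained in the union of the surviving particles of $X_0$ and an independent Poisson process of intensity $(1-\rme^{-t})a$. Thus $\mc P_bP_t\preceq\mc P_b$ whenever $a\le b$.
\end{itemize}

\subsubsection*{Clusters}
A \emph{block} is a closed unit cube with integer vertices. Two blocks \emph{touch} if they intersect, and connectedness always refers to this relation. We identify a set of blocks with its union. A block is \emph{occupied} if it meets $H(\omega)$. The set of occupied blocks is $O(\omega)$, and its components are the \emph{clusters}. A \emph{boundary block} is an occupied block that touches an unoccupied one. We measure the amount of liquid in $Q_L$ by
\[
\phi_L(\omega):=|O(\omega)\cap Q_L|/|Q_L|\;.
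\]

For a finite set of blocks $\Sigma$, let $U=U_\Sigma(\omega)$ be the union of the components of $O(\omega)\cup\Sigma$ that contain a block of $\Sigma$. The ball around a particle lies in $U$ or is disjoint from $U$, and $\omega\cap U$ determines $U$. Let $G$ be the set of $x$ such that $B(x)$ meets no block that intersects $U$. Volumes of disjoint halos add up. Therefore, under $\pi_{a,S}$ with $S\subset\Sigma$,
\begin{equation}
\label{markov}
\text{given $\omega\cap U$, the configuration $\omega\setminus U$ has law $\pi_{a\id_G}\preceq\pi_a$.}
\end{equation}

\subsubsection*{Equilibrium estimates}
The next two lemmas contain all the low temperature input. They are proved in Appendix \ref{app:a}.

\begin{lemma}
\label{lem:bd}
There is $q=q(d,\beta)$, with $q\to0$ as $\beta\to\infty$, such that for every bounded Borel set $D$ and every finite set of blocks $\Gamma$,
\[
\pi_{\beta\id_D}(\text{all blocks of $\Gamma$ are boundary blocks})\le q^{|\Gamma|}\;.
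\]
\end{lemma}

From now on $\beta\ge\beta_0(d)$, where $\beta_0\ge5$ is so large that $q$ is below finitely many dimensional constants that appear in the proofs. We call a profile \emph{admissible} if $a\le\beta+R^{-1}\id_W$ for some $R\ge1$ and some cube $W$ of side $R$.

\begin{lemma}
\label{lem:static}
The following bounds hold uniformly over admissible profiles $a$.
\begin{itemize}
\item[(i)] If $\Sigma\ne\emptyset$, $S\subset\Sigma$ and $u\ge0$, then
\[
\pi_{a,S}\big(|U_\Sigma|>C(|\Sigma|+u)^{d/(d-1)}\big)\le\rme^{-u}\;.
\]
\item[(ii)] There is an integer $K=K(d,\beta)\ge3$ such that, if $S\subset\Sigma=Q_{2L}$ and $1\le u\le L^{d-1}$, then
\[
\pi_{a,S}\big(|U_\Sigma\setminus Q_{(K-1)L}|>Cu^{d/(d-1)}\big)\le CL\rme^{-u}\;.
\]
\item[(iii)] If $a\le\beta+\eta\id_W$, with $\eta\le1$ and $W$ a cube, then
\[
\pi_a\big(\phi_L\ge\tfrac1{100}\big)\le\exp\big\{-|Q_L|/(400L)+2\eta|W|\big\}\;.
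\]
\end{itemize}
\end{lemma}

We fix $\delta:=10^{-4}(9K)^{-d}$ and set $\bar z:=\beta+2\delta/L$. A profile is \emph{moderate} if $a\le\beta+(2\delta/L)\id_W$ for some cube $W$ of side $18KL$. Moderate profiles are admissible, and for them Lemma \ref{lem:static} gives
\begin{align}
\label{small}
&\pi_a(\text{a given block lies in a cluster with at least $n$ blocks})\le\eps_L\;,\\
\label{confine}
&\pi_{a,S}(U_\Sigma\not\subset Q_{KL})\le\eps_L\qquad\text{if }S\subset\Sigma=Q_{2L}\;,\\
\label{dilute}
&\pi_a\big(\phi_L\ge\tfrac1{100}\big)\le\rme^{-cL^{d-1}}\;.
\end{align}
For \eqref{small}, use (i) with a single block and note that $n^{(d-1)/d}\ge\log^{3/2}L$. For \eqref{confine}, use (ii) with $u=\log^2L$ and recall that every block of $U_\Sigma$ is connected to $\Sigma$ within $U_\Sigma$. We shall also use integer translates of these estimates.

\subsection{Evaporation on the diffusive scale}
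\label{sec:2.2}

A \emph{test function} is an increasing function with values in $[0,1]$ that depends only on $\omega\cap\Lambda$. On configurations not contained in $\Lambda$, the operators $\mc L_a$ and $P_t$ act through $\omega\cap\Lambda$.

\subsubsection*{Stochastic barriers}
Let $f$ be a test function and $\nu=\pi_{b,S}$. Applying \eqref{gnz} to the death term,
\begin{equation}
\label{gain0}
\nu(\mc L_af)=\int_\Lambda\!\rmd x\;\nu\Big(\big[a(x)r(x,\omega\cap\Lambda)-b(x)r_S(x,\omega)\big]D_xf\Big)\;.
\end{equation}
Since $D_xf\ge0$ and $r(x,\omega\cap\Lambda)\le r_S(x,\omega)$, this implies
\begin{equation}
\label{gain}
\nu(\mc L_af)\le-\int_\Lambda\!\rmd x\;(b-a)(x)\,\nu\big(r_S(x,\cdot)D_xf\big)\;.
\end{equation}

\begin{lemma}
\label{lem:comp}
Let $\nu_t$, $t\in[0,T]$, be a curve of measures of the form \eqref{gibbs}, with profiles bounded by a common profile, which is $C^1$ in total variation. Suppose that $\dot\nu_t(f)\ge\nu_t(\mc L_af)-\eps(t)$ for all test functions $f$. Then, for all test functions,
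\[
\nu_0(P_Tf)\le\nu_T(f)+\int_0^T\!\rmd t\;\eps(t)\;.
\]
The same holds with both inequalities and the sign of $\eps$ reversed.
\end{lemma}

\begin{proof}
The function $f_t:=P_{T-t}f$ is a test function, and $|\mc L_af_t|$ is bounded by a multiple of $1+\#\omega$, which is integrable. Hence $\frac{\rmd}{\rmd t}\nu_t(f_t)=\dot\nu_t(f_t)-\nu_t(\mc L_af_t)\ge-\eps(t)$.
\end{proof}

\subsubsection*{Translations and positivity of the mobility}
Let $e$ be the first coordinate vector, and let $\partial_e$ be the derivative in $x$ along $e$.

\begin{lemma}
\label{lem:ward}
Let $b$ be a Lipschitz profile, and set
\[
\nu_s:=\pi_{b(\cdot-se),S+se}\;,\qquad\rho_s(x,\omega):=b(x-se)\,r_{S+se}(x,\omega)\;.
\]
Then $s\mapsto\nu_s$ is $C^1$ in total variation and, for every bounded measurable $f$,
\begin{equation}
\label{ward}
\frac{\rmd}{\rmd s}\nu_s(f)=-\int\!\rmd x\;\nu_s\big(\partial_e\rho_s(x,\cdot)\,D_xf\big)\;.
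\end{equation}
\end{lemma}

\begin{proof}
Let $w_{k,s}(x_1,\dots,x_k):=\prod_ib(x_i-se)\,\rme^{-\beta|H(\{x_1,\dots,x_k\})\setminus(S+se)|}$. Then
\[
\nu_s(f)=\frac1Z\sum_{k\ge0}\frac1{k!}\int f\,w_{k,s}\;,
\]
where $Z$ does not depend on $s$. The function $w_{k,s}$ is the translate by $(se,\dots,se)$ of the compactly supported Lipschitz function $w_{k,0}$, whose gradient has $L^1$ norm at most exponential in $k$. So the series is $C^1$ in $L^1$, and $\partial_sw_{k,s}=-\sum_ie\cdot\nabla_{x_i}w_{k,s}$. By symmetry, the $k$ terms of this sum have the same integral against $f$. Since $w_{k,s}=w_{k-1,s}\,\rho_s(x_k,\{x_1,\dots,x_{k-1}\})$, we get
\[
\frac{\rmd}{\rmd s}\nu_s(f)=-\int\!\rmd x\;\nu_s\big(\partial_e\rho_s(x,\omega)f(\omega\cup x)\big)\;.
\]
As $\int\rmd x\,\partial_e\rho_s(x,\omega)=0$, we may subtract $f(\omega)$ from $f(\omega\cup x)$.
\end{proof}

\begin{proposition}
\label{prop:mob}
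In the setting of Lemma \ref{lem:ward}, assume that $b$ equals a constant $z$ on $\Lambda-se$ for all $s\in[0,s_*]$, and that $a\le(z-h)\id_\Lambda$ with $h>0$. Let $v:=h/(z\beta v_{d-1})$. Then
\[
\nu_0(P_tf)\le\nu_{vt}(f)
\]
for every test function $f$ and every $t\le s_*/v$.
\end{proposition}

\begin{proof}
Only $x\in\Lambda$ contributes to \eqref{ward}. For almost every such $x$, \eqref{lip} gives $v|\partial_e\rho_s|\le h\,r_{S+se}$. Therefore, by \eqref{gain},
\[
\frac{\rmd}{\rmd t}\nu_{vt}(f)\ge-h\int_\Lambda\!\rmd x\;\nu_{vt}\big(r_{S+vte}(x,\cdot)D_xf\big)\ge\nu_{vt}(\mc L_af)\;,
\]
and Lemma \ref{lem:comp} applies with $\eps=0$.
\end{proof}

The proposition holds at every temperature. It says that a deficit $h$ in the activity pushes back any equilibrium interface at a speed at least proportional to $h$.

\subsubsection*{Evaporation and mixing times}
The number of particles is unbounded, and $N$ particles need a time of order $\log N$ to die out. We therefore define the mixing time of the dynamics with profile $\beta\id_{Q_L}$ by
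\[
T_{\mathrm{mix}}(L):=\inf\Big\{t\colon\sup_{\omega\subset Q_L,\;\#\omega\le\rme^L}\big\|P_t(\omega,\cdot)-\pi_{\beta\id_{Q_L}}\big\|_{\mathrm{TV}}\le\tfrac14\Big\}\;.
\]
As the dense initial state we take $\mc P_{\beta\id_{Q_L}}$, which is the law of the fluid when the whole box is a source.

\begin{theorem}
\label{thm:box}
Let $d\ge2$ and $\beta\ge\beta_0(d)$. There are $c,C>0$ such that the following holds for all large $L$. Let $X_t$ be the Glauber dynamics with profile $(\beta-h)\id_{Q_L}$, where $0\le h\le\beta$, and initial law $\mc P_{\beta\id_{Q_L}}$.
\begin{itemize}
\item[(a)] If $h=0$ and $t\le cL^2$, then $\bb P\big(\phi_L(X_t)\le\frac12\big)\le\rme^{-cL^{d-1}}$.
\item[(b)] If $t\ge CL/(h+L^{-1})$, then $\bb P\big(\phi_L(X_t)\ge\frac1{50}\big)\le\rme^{-cL^{d-1}}$.
\item[(c)] $cL^2\le T_{\mathrm{mix}}(L)\le CL^2$.
\end{itemize}
\end{theorem}

Statements (a) and (b) with $h=0$ are the Lifshitz law, with deviations bounded at the surface order considered in \cite{BBP}. The dependence on $h$ in (b) is the one predicted by \eqref{law} when $\kappa$ is of order $1/L$. The proof of (a) also shows that, in equilibrium, going from $\phi_L\ge9/10$ to $\phi_L\le1/2$ in a time $sL^2\ge1$ has probability at most $2\exp(-cL^{d-1}/\sqrt s)$. The factor $1/\sqrt s$ agrees with the short time behavior of the Allen--Cahn action when nucleations are allowed \cite{KORV}.

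\subsection{Proof of Theorem \ref{thm:box}}
\label{sec:2.3}

Throughout this subsection $\Lambda=Q_L$. We treat the upper bounds first.

\medskip
\noindent{\it Proof of \rm(b).}
Choose a Lipschitz profile $b$ with $\bar z\id_{Q_{4KL}}\le b\le\bar z\id_{Q_{5KL}}$. Take $S=Q_{L+1}$ and $s_*=3KL$, and let $\nu_s$ be as in Lemma \ref{lem:ward}. The profile $b_*:=b(\cdot-s_*e)$ is moderate and equals $\bar z$ on $\Lambda$. Balls centered in $\Lambda$ lie in $S$, so under $\nu_0$ the configuration $\omega\cap\Lambda$ has law $\mc P_{\bar z\id_\Lambda}$. If $a\le(\bar z-h')\id_\Lambda$ with $h'>0$, Proposition \ref{prop:mob} gives
\begin{equation}
\label{swept}
\mc P_{\bar z\id_\Lambda}(P_tf)\le\nu_{s_*}(f)\qquad\text{for all test functions $f$ and }t\ge CL/h'\;.
\end{equation}
Here times larger than $s_*/v$ are covered because $\mc P_{\bar z\id_\Lambda}P_t\preceq\mc P_{\bar z\id_\Lambda}$.

We apply this with $h'=h+2\delta/L$. Let $U=U_\Sigma$ with $\Sigma=Q_{2L}+s_*e$. The cube $Q_{KL}+s_*e$ is disjoint from $\Lambda$. By Lemma \ref{lem:static}(ii), with $u$ a small multiple of $L^{d-1}$, we have $|U\cap\Lambda|\le|\Lambda|/100$ except with $\nu_{s_*}$-probability $\rme^{-cL^{d-1}}$. By \eqref{markov} and \eqref{dilute}, we have $\phi_L(\omega\setminus U)<1/100$ except with probability $\rme^{-cL^{d-1}}$. Hence $\nu_{s_*}(\phi_L\ge1/50)\le2\rme^{-cL^{d-1}}$, and (b) follows from \eqref{swept}.

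\medskip
\noindent{\it Proof of the upper bound in \rm(c).}
Let $\Theta(L)$ be the smallest number $\Theta\ge1$ such that
\[
\Var_{\pi_a}(f)\le\Theta\int\!\rmd x\;a(x)\,\pi_a\big(r(x,\cdot)(D_xf)^2\big)
\]
for all bounded $f$ and all profiles $a\le(\beta+\delta/L)\id_{Q_L}$. The Poisson measure satisfies the Poincar\'e inequality $\Var_{\mc P_a}(f)\le\int\rmd x\,a(x)\mc P_a((D_xf)^2)$, see \cite[Ch.~18]{LP}. The density $\rmd\pi_a/\rmd\mc P_a$ lies between $\rme^{-CL^d}$ and $\rme^{CL^d}$, and $r\ge r_*$. Therefore
\begin{equation}
\label{crude}
\Theta(L)\le\rme^{CL^d}\;.
\end{equation}
Applying the definition of $\Theta$ to the indicators of $\{f>u\}$ and integrating in $u$, we get, for the same profiles and bounded $f$,
\begin{equation}
\label{cheeger}
\pi_a\big(|f-\pi_a(f)|\big)\le2\Theta(L)\int\!\rmd x\;a(x)\,\pi_a(|D_xf|)\;.
\end{equation}
We shall bound $\Theta(L)$ in terms of $\Theta(4n)$. The tool is the following estimate on covariances with local functions.

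\begin{lemma}
\label{lem:cov}
Let $\nu=\pi_{b,S}$ with $b\le\bar z$, and let $j\in\bb Z^d$ be such that $S$ is disjoint from $j+Q_{4n}$. Let $\mc B$ be the event that a cluster with at least $n$ blocks meets $j+Q_{2n}$. If $0\le f\le1$, $|g|\le1$, and $g$ depends only on the particles in $j+Q_{2n}$, then
\[
|\Cov_\nu(f,g)|\le2\Theta(4n)\int_{j+Q_{4n}}\!\rmd y\;b(y)\,\nu(|D_yf|)+Cn^d\nu(\mc B)^{1/2}\;.
\]
\end{lemma}

\begin{proof}
Take $j=0$. Let $\Sigma$ consist of the blocks that meet $S$ or the support of $b$ and are not contained in $Q_{4n}$. Let $\mc G$ be the $\sigma$-field generated by $\omega\cap U_\Sigma$. By \eqref{markov}, the remaining particles have conditional law $\pi_{b\id_G}$, and $b\id_G\le(\beta+\delta/(4n))\id_{Q_{4n}}$. By \eqref{cheeger}, $\nu(|\Cov_\nu(f,g|\mc G)|)$ is bounded by the first term in the statement. It remains to bound $\nu(|\nu(g|\mc G)-\nu(g)|)$.

Let $\mc B'\in\mc G$ be the event that $U_\Sigma$ meets $Q_{2n}$. Then $\mc B'\subset\mc B$. Put $N:=\#(\omega\cap Q_{2n})$. Outside $\mc B'$, the conditional law of $\omega\cap Q_{2n}$ is its law under $\pi_{b\id_G}\preceq\nu$. A monotone coupling then gives
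\[
|\nu(g|\mc G)-\nu(g)|\le2\big[\nu(N)-\nu(N|\mc G)\big]\qquad\text{outside }\mc B'\;.
\]
The bracket has mean zero, so its integral over the complement of $\mc B'$ is at most $\nu(N\id_{\mc B'})$. Thus $\nu(|\nu(g|\mc G)-\nu(g)|)\le2\nu((1+N)\id_{\mc B})$. We conclude by the Cauchy--Schwarz inequality and $\nu\preceq\mc P_b$.
\end{proof}

Fix a profile $a\le(\beta+\delta/L)\id_\Lambda$. We proceed in four steps.

\smallskip\noindent
1) \emph{Removal of the droplet.} Use \eqref{swept} with $h'=\delta/L$. By \eqref{confine}, the set $U$ in the proof of (b) is disjoint from $\Lambda$ except with probability $\eps_L$. By \eqref{markov}, there is $T_1\le CL^2$ such that, for all test functions,
\begin{equation}
\label{step1}
\mc P_{\bar z\id_\Lambda}(P_{T_1}f)\le\pi_{b_*}(f)+\eps_L\;.
\end{equation}

\smallskip\noindent
2) \emph{Relaxation of the vapor.} Let $a_0$ be either $b_*$ or $0$. For $T_2>0$ to be chosen, set
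\[
a_t:=a+\rme^{-t/T_2}(a_0-a)\;,\qquad\mu_t:=\pi_{a_t}\;.
\]
These profiles are moderate. Differentiating the density of $\mu_t$ gives
\begin{equation}
\label{dmu}
\dot\mu_t(f)=\int\!\rmd x\;\dot a_t(x)\Big[\mu_t\big(r(x,\cdot)D_xf\big)+\Cov_{\mu_t}\big(f,r(x,\cdot)\big)\Big]\;.
\end{equation}
We apply Lemma \ref{lem:cov} to $g=r(x,\cdot)$, with $j$ a lattice point nearest to $x$. By \eqref{small} and a union bound, $\mu_t(\mc B)\le\eps_L$. Since $|\dot a_t|$ and $a_t$ are bounded by multiples of $a\vee a_0$, every test function satisfies
\begin{equation}
\label{dmu2}
|\dot\mu_t(f)|\le\frac{C\rme^{-t/T_2}}{T_2}\Big[n^d\,\Theta(4n)\int_\Lambda\!\rmd y\;(a\vee a_0)(y)\,\mu_t(D_yf)+\eps_L\Big]\;.
\end{equation}
If $a_0=b_*$, then $a_0-a\ge\delta/L$ on $\Lambda$, and \eqref{gain} gives
\[
\mu_t(\mc L_af)\le-\frac{r_*\delta}L\,\rme^{-t/T_2}\int_\Lambda\!\rmd y\;\mu_t(D_yf)\;.
\]
If $a_0=0$, then $\mu_t$ is supported on configurations in $\Lambda$, and \eqref{gain0} gives
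\[
\mu_t(\mc L_af)\ge r_*\,\rme^{-t/T_2}\int_\Lambda\!\rmd y\;a(y)\,\mu_t(D_yf)\;.
\]
Choose $T_2=CLn^d\Theta(4n)$ with $C$ large. Then Lemma \ref{lem:comp} applies in both cases, in opposite directions, with total error $\eps_L$. Moreover, \eqref{dmu} implies $\|\mu_t-\pi_a\|_{\mathrm{TV}}\le CL^d\rme^{-t/T_2}$. Let $T:=T_1+T_2\log^2L$. Together with \eqref{step1}, we obtain for all test functions
\begin{equation}
\label{step2}
\pi_a(f)-\eps_L\le P_Tf(\emptyset)\le\mc P_{\bar z\id_\Lambda}(P_Tf)\le\pi_a(f)+\eps_L\;.
\end{equation}

\smallskip\noindent
3) \emph{Coupling and spectral gap.} Take $f=\min\{L^{-d-1}\#(\omega\cap\Lambda),1\}$ in \eqref{step2}. As the Poisson tail beyond $L^{d+1}$ is $\eps_L$, the monotonically coupled processes started from $\emptyset$ and from $\mc P_{\bar z\id_\Lambda}$ agree at time $T$, except with probability $\eps_L$. The same is then true for any initial law dominated by $\mc P_{\bar z\id_\Lambda}$, including $\pi_a$. Starting from an arbitrary $\omega$, all initial particles are dead at time $2L$, except with probability $\#\omega\,\rme^{-2L}$. Therefore, with $T':=T+2L$,
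\begin{equation}
\label{tv}
\|P_{T'}(\omega,\cdot)-\pi_a\|_{\mathrm{TV}}\le\#\omega\,\rme^{-2L}+\eps_L\;.
\end{equation}
Let $V:=1+\rme^{-L}\#\omega$. The expected number of particles at time $T'$ is at most $\#\omega\,\rme^{-2L}+CL^d$. Hence \eqref{tv} gives $|P_{T'}f-\pi_a(f)|\le V/2$ whenever $|f|\le V$. Iterating, for $|f|\le1$ we get
\[
\|P_{kT'}f-\pi_a(f)\|_{L^2(\pi_a)}\le2^{-k}\|V\|_{L^2(\pi_a)}\;,\qquad k\ge1\;.
\]
By the spectral theorem, the spectral gap is at least $(\log2)/T'$.

\smallskip\noindent
4) \emph{Iteration.} The errors $\eps_L$ above do not involve $\Theta$, and all bounds are uniform in $a$. We have thus shown that, for large $L$,
\begin{equation}
\label{rec}
\max\{\Theta(L),T_{\mathrm{mix}}(L)\}\le CL^2+CLn^d\,\Theta(4n)\log^2L\;.
\end{equation}
Inserting \eqref{crude} on the right gives $\Theta(L)\le\exp(C\log^{3d}L)$. Applied at scale $4n$, this yields $\Theta(4n)\le\exp(C(\log\log L)^{3d})=L^{o(1)}$. A second use of \eqref{rec} proves
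\begin{equation}
\label{theta}
\Theta(L)\le CL^2\;,\qquad T_{\mathrm{mix}}(L)\le CL^2\;.
\end{equation}

\medskip
\noindent{\it Proof of \rm(a).}
Write $\pi=\pi_{\beta\id_\Lambda}$ and $\mc L=\mc L_{\beta\id_\Lambda}$. We construct a function $F$ that measures the volume of the liquid and is left unchanged by most births and deaths.

\smallskip\noindent
1) \emph{The filtered volume.} Let $m_k:=2^km_0$ and $\theta_k:=2^{-k-3}$, where $m_0=m_0(d)$ is a large integer. The boxes of level $0$ are the blocks. For $k\ge1$, the boxes of level $k$ form a regular partition of $\bb R^d$ into cubes of side $\ell_k:=m_1\cdots m_k$. Each consists of $m_k^d$ boxes of level $k-1$, its children. We write $3Q$ for the union of the boxes that have the same level as $Q$ and intersect it.

Let $\psi_k$ be continuous, equal to $0$ on $[0,\theta_k]$, equal to $1$ on $[1-\theta_k,1]$, and affine in between. For a block $Q$, set $\Phi(Q)=1$ if $Q$ is occupied and $\Phi(Q)=0$ otherwise. For a box $Q$ of level $k\ge1$, let $A(Q)$ be the average of $\Phi$ over its children, and set $\Phi(Q):=\psi_k(A(Q))$. With $J:=\lceil2\log\log L\rceil$, so that $2^J\ge\log L$ and $\ell_J=L^{o(1)}$, define
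\[
F:=\ell_J^d\sum_{Q\text{ of level }J}\Phi(Q)\;.
\]
The product of the Lipschitz constants $(1-2\theta_k)^{-1}$ is at most $4/3$. By induction, $\Phi(Q)$ is at most $4/3$ times the fraction of occupied blocks in $Q$, and $1-\Phi(Q)$ is at most $4/3$ times the fraction of unoccupied ones. Hence, for configurations in $\Lambda$ and large $L$,
\begin{equation}
\label{Fphi}
\phi_L\ge\tfrac9{10}\ \Rightarrow\ F\ge\tfrac8{10}|\Lambda|\;,\qquad\phi_L\le\tfrac12\ \Rightarrow\ F\le\tfrac7{10}|\Lambda|\;.
\end{equation}
A birth or a death affects at most $3^d$ blocks. So it changes $F$ by at most $C_d$, and it changes $A(Q)$ at level $k$ by at most $\frac43\,3^d\ell_k^{-d}\le\theta_k/2$.

\smallskip\noindent
2) \emph{Where $F$ can change.} A block $Q$ is \emph{calm} if $\Phi$ is constant on the blocks of $3Q$. A box $Q$ of level $k\ge1$ is \emph{calm} if, for some $\sigma\in\{0,1\}$, all boxes $Q'\subset3Q$ of level $k$ satisfy $|A(Q')-\sigma|\le\theta_k/2$. At every level, a calm box and its neighbors share the same value $\Phi\in\{0,1\}$. At levels $k\ge1$, one birth or death cannot change $\Phi$ on a calm box.

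We claim that if $Q$ has level $k\ge1$ and is not calm, then $3Q$ contains at least $2\cdot3^d$ boxes of level $k-1$ that are not calm. Suppose it contains fewer. Then $\Phi$ differs on at most $C_d$ pairs of adjacent boxes of level $k-1$ in $3Q$. By the discrete $\ell^1$ Poincar\'e inequality in a cube of side $3m_k$, the sum over these boxes of the distance of $\Phi$ from its mean is at most $C_dm_k$. At least half of the values belong to $\{0,1\}$, so the same bound holds, with a larger $C_d$, for the distance from some $\sigma\in\{0,1\}$. Thus $|A(Q')-\sigma|\le C_dm_k^{1-d}\le\theta_k/2$ for every $Q'\subset3Q$ of level $k$, provided $m_0$ is large. This contradicts the assumption on $Q$.

Let $\mc F_J$ be the set of boxes of level $J$ that are not calm. Recursively, let $\mc F_{k-1}$ be the set of boxes of level $k-1$ that are not calm and lie in $3Q$ for some $Q\in\mc F_k$. By the claim, $\#\mc F_{k-1}\ge2\,\#\mc F_k$. Put $\mc N:=\#\mc F_0$.

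If a jump changes $F$, it changes $\Phi$ on a nested chain of boxes, one for each level. The boxes of positive level in this chain are not calm, so the one of level $1$ belongs to $\mc F_1$. The status of a given block changes at rate at most $C$: births near it occur at bounded rate, and at most one particle can make it unoccupied by dying. We conclude that
\begin{equation}
\label{rate}
\text{the total rate of the jumps that change $F$ is at most $C\mc N$.}
\end{equation}

\smallskip\noindent
3) \emph{An exponential moment.} Suppose $\mc N=m\ge1$, so that $\#\mc F_k\le2^{-k}m$. A set of at most $xy$ elements, with $y\ge1$, has at most $(\rme y)^x$ subsets of size at most $x$. There are at most $(C_dL^d)^{2^{-J}m}\le C_d^m$ choices for $\mc F_J$. Given $\mc F_k$, there are at most $(\rme(3m_k)^d)^{2^{1-k}m}$ choices for $\mc F_{k-1}$. Since $\sum_k2^{-k}\log m_k<\infty$, there are at most $C_d^m$ choices for $\mc F_0$.

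A block that is not calm is a boundary block or touches one. So the blocks touching $\mc F_0$ include at least $3^{-d}m$ boundary blocks. By Lemma \ref{lem:bd}, $\pi(\mc N=m)\le(C_dq^{3^{-d}})^m\le\rme^{-2m}$. Therefore
\begin{equation}
\label{expN}
\pi(\rme^{\mc N})\le2\;.
\end{equation}

\smallskip\noindent
4) \emph{Forward and backward martingales.} Consider the stationary process and write $F_t=F(X_t)$. For $|\alpha|\le1$ let $g_\alpha:=\rme^{-\alpha F}\mc L\rme^{\alpha F}$, a bounded function. The exponential martingale with parameter $\alpha$, and that of the time reversed process with parameter $-\alpha$, give
\[
\bb E_\pi\exp\Big\{\alpha(F_t-F_0)-\int_0^t\!\rmd s\;g_{\pm\alpha}(X_s)\Big\}=1\;.
\]
By \eqref{rate}, $g_\alpha+g_{-\alpha}\le C\alpha^2\mc N$. Two applications of the Cauchy--Schwarz inequality, followed by Jensen's inequality in time, yield
\[
\Big(\bb E_\pi\,\rme^{\alpha(F_t-F_0)/2}\Big)^2\le\bb E_\pi\exp\Big\{C\alpha^2\int_0^t\!\rmd s\;\mc N(X_s)\Big\}\le\pi\big(\rme^{C\alpha^2t\mc N}\big)\;.
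\]
For $t\ge1$, take $\alpha=-c/\sqrt t$. By \eqref{expN} and \eqref{Fphi},
\begin{equation}
\label{fast}
\bb P_\pi\big(\phi_L(X_0)\ge\tfrac9{10},\ \phi_L(X_t)\le\tfrac12\big)\le2\exp\{-cL^d/\sqrt t\}\;.
\end{equation}

\smallskip\noindent
5) \emph{The initial condition.} Let $\tilde\pi:=\pi_{\beta\id_\Lambda,S}$ with $S=Q_{L+1}\setminus Q_{L-1}$. Then $\tilde\pi\le\rme^{\beta|S|}\pi$, with $|S|\le CL^{d-1}$, and $\tilde\pi\preceq\mc P_{\beta\id_\Lambda}$.

Take independent Poisson configurations $\omega$ in $Q_L$ and $\xi$ in $Q_{L-1}$, both of intensity $\beta$, and condition on $\xi\cap H(\omega)=\emptyset$. Then $\omega$ has law $\tilde\pi$ and $\xi$ has law $\pi_{\beta\id_{Q_{L-1}}}$. Given $\xi$, the configuration $\omega$ is Poisson of intensity $\beta$ on $Q_L\setminus H(\xi)$. By \eqref{dilute}, except with probability $\rme^{-cL^{d-1}}$, a fraction at least $99/100$ of the blocks of $\Lambda$ avoids $H(\xi)$. These blocks contain a particle of $\omega$ independently, with probability $1-\rme^{-\beta}\ge99/100$. Hence $\tilde\pi(\phi_L<9/10)\le\rme^{-cL^{d-1}}$.

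By monotonicity and \eqref{fast}, the process started from $\mc P_{\beta\id_\Lambda}$ satisfies, for $t\ge1$,
\[
\bb P\big(\phi_L(X_t)\le\tfrac12\big)\le\rme^{-cL^{d-1}}+2\exp\{CL^{d-1}-cL^d/\sqrt t\}\;.
\]
This proves (a) when $t$ is a small multiple of $L^2$. Smaller times follow because the law of $X_t$ is stochastically decreasing in $t$.

\medskip
\noindent{\it Proof of the lower bound in \rm(c).}
For $t\le cL^2$, statement (a) and \eqref{dilute} show that $\mc P_{\beta\id_\Lambda}P_t$ is at distance $1-o(1)$ from $\pi$. Since $\mc P_{\beta\id_\Lambda}(\#\omega>\rme^L)\to0$, some $\omega$ with $\#\omega\le\rme^L$ satisfies $\|P_t(\omega,\cdot)-\pi\|_{\mathrm{TV}}>1/4$.
\qed

\section{A droplet surrounded by vapor}
\label{sec:3}

In this section we determine the lifetime of a droplet in a container of arbitrary size.

\subsection{Motivation}
\label{sec:3.1}

In Theorem \ref{thm:box} the vapor enters from the walls, whereas the Lifshitz law concerns a droplet far from any boundary. Proposition \ref{prop:mob} needs an excess of activity wherever particles are translated. In a very large container, a uniform excess of order $1/L$ would turn the vapor into liquid. We therefore translate only a neighborhood of the droplet. This strains the vapor around it, but the strain is of order $1/L$ and the vapor relaxes it quickly.

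\subsection{Preliminaries}
\label{sec:3.2}

For a function of $\omega$ that is Lipschitz in the positions, let $\partial_x$ denote the derivative along $e$ with respect to the position of the particle $x\in\omega$. Set $V_s(\omega):=|H(\omega)\setminus(S+se)|$. Then $|\partial_xV_s|\le v_{d-1}$.

\begin{lemma}
\label{lem:local}
Let $\chi$ be smooth with compact support, and let $b$ be a profile that is constant on a neighborhood of the support of $\chi$. Set $\nu_s:=\pi_{b,S+se}$ and $\rho_s:=b\,r_{S+se}$. Then $s\mapsto\nu_s$ is $C^1$ in total variation and, for bounded measurable $f$,
\begin{equation}
\label{localward}
\frac{\rmd}{\rmd s}\nu_s(f)=-\int\!\rmd x\;\nu_s\big(\partial_e(\chi\rho_s)(x,\cdot)\,D_xf\big)+\Cov_{\nu_s}(f,Y_s)\;,
\end{equation}
where
\[
Y_s(\omega):=\sum_{x\in\omega}\big[\partial_e\chi(x)+\beta(1-\chi(x))\,\partial_xV_s(\omega)\big]\;.
\]
\end{lemma}

\begin{proof}
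We have $V_s(\omega)=V_0(\omega-se)$. As in Lemma \ref{lem:ward}, the curve is therefore $C^1$, with $\partial_sV_s=-\sum_x\partial_xV_s$ almost everywhere, and
\[
\frac{\rmd}{\rmd s}\nu_s(f)=\Cov_{\nu_s}\Big(f,\beta\sum_{x\in\omega}\partial_xV_s\Big)\;.
\]
Call $I(f)$ the first term on the right of \eqref{localward}. As before, in $I(f)$ we may replace $D_xf$ by $f(\omega\cup x)$. Since $\partial_e(\chi\rho_s)=\rho_s[\partial_e\chi-\beta\chi\,\partial_xV_s(\omega\cup x)]$, formula \eqref{gnz} gives
\[
I(f)=\nu_s\Big(f\sum_{x\in\omega}\big[\beta\chi(x)\,\partial_xV_s-\partial_e\chi(x)\big]\Big)\;.
\]
This is a covariance, because $I(1)=0$. Subtracting the two identities proves the lemma.
\end{proof}

\subsection{Lifetime of the droplet}
\label{sec:3.3}

We prepare the droplet by letting the fluid equilibrate around the source $Q_{L+1}$, which is switched off at time zero.

\begin{theorem}
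\label{thm:drop}
Let $d\ge2$ and $\beta\ge\beta_0(d)$. There are $c,C>0$ such that the following holds for all large $L$, uniformly over bounded Borel sets $D\supset Q_L$. Let $X_t$ be the Glauber dynamics with profile $\beta\id_D$ and initial law $\pi_{\beta\id_D,Q_{L+1}}$.
\begin{itemize}
\item[(a)] If $t\le cL^2$, then $\bb P\big(\phi_L(X_t)\le\frac12\big)\le\rme^{-cL^{d-1}}$.
\item[(b)] If $t\ge CL^2$, then $\bb P\big(\phi_L(X_t)\ge\frac1{50}\big)\le\eps_L$. Moreover, any given block lies in a cluster of $X_t$ with at least $\log^3L$ blocks with probability at most $\eps_L$.
\end{itemize}
\end{theorem}

The second assertion in (b) excludes that the droplet has merely moved elsewhere.

\medskip
\noindent{\it Proof of \rm(a).}
The initial configuration in $Q_L$ has law $\mc P_{\beta\id_{Q_L}}$. So $X_t$ dominates the process of Theorem \ref{thm:box}(a).

\medskip
\noindent{\it Proof of \rm(b).}
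Both events are increasing, so we may enlarge $D$ and assume that $D\supset W:=Q_{9KL}$. Take $\Lambda=D$, $a=\beta\id_D$, $S=Q_{L+1}$, and the moderate profile $b:=a+(\delta/L)\id_W$. Choose a smooth $\chi$ with
\[
\id_{Q_{7KL}}\le\chi\le\id_{Q_{8KL}}\;,\qquad|\nabla\chi|\le C/L\;.
\]
Let $\nu_s$ be as in Lemma \ref{lem:local}, with $0\le s\le5KL$. By \eqref{gain}, every test function satisfies
\begin{equation}
\label{gainW}
\nu_s(\mc L_af)\le-\frac{r_*\delta}L\int_W\!\rmd x\;\nu_s(D_xf)\;.
\end{equation}
We claim that
\begin{equation}
\label{claim}
\Big|\frac{\rmd}{\rmd s}\nu_s(f)\Big|\le C\int_W\!\rmd x\;\nu_s(D_xf)+\eps_L\;.
\end{equation}
The first term in \eqref{localward} satisfies this bound by \eqref{lip}. To treat the covariance, we write $Y_s$ as a sum of small local functions.

Let $U=U_\Sigma$ with $\Sigma=Q_{2L}+\lfloor s\rfloor e$, a set that contains the source. By \eqref{confine}, $U\subset Q_{6KL}$ except with probability $\eps_L$. By \eqref{markov} and \eqref{small}, it follows that
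\begin{equation}
\label{far}
\nu_s\big(\text{a cluster with at least $n$ blocks meets $W\setminus Q_{6KL}$}\big)\le\eps_L\;.
\end{equation}
Decompose $Y_s=\sum_{\mc C}Y_{\mc C}$, where $Y_{\mc C}$ is the contribution of the particles in the cluster $\mc C$. If $\mc C$ does not meet the source, a small rigid translation of its particles leaves $V_s$ unchanged. Thus $\sum_{x\in\omega\cap\mc C}\partial_xV_s=0$. In $Y_{\mc C}$ we may then replace $1-\chi(x)$ by $\chi(x_0)-\chi(x)$, for any fixed $x_0\in\mc C$. This gives
\begin{equation}
\label{YC}
|Y_{\mc C}|\le CL^{-1}\,|\mc C|\;\#(\omega\cap\mc C)\;.
\end{equation}
Let $\mc J$ be the set of blocks that meet the closure of $Q_{8KL}\setminus Q_{7KL}$. A cluster with no block in $\mc J$ lies inside $Q_{7KL}$ or outside $Q_{8KL}$. In both cases $Y_{\mc C}=0$.

Order the blocks lexicographically. For $Q\in\mc J$, put $g_Q:=Y_{\mc C}$ if $Q$ is the first block of $\mc J$ in a cluster $\mc C$ that has fewer than $n$ blocks and at most $n^2$ particles. Otherwise put $g_Q:=0$. Such a cluster cannot meet the source, so $|g_Q|\le Cn^3/L$ by \eqref{YC}. Moreover, $g_Q$ depends only on the particles in $j+Q_{2n}$, where $j$ is a vertex of $Q$.

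We have $Y_s=\sum_Qg_Q$ unless the event in \eqref{far} occurs or some block in $W$ contains more than $n$ particles. By Poisson domination, this has probability at most $\eps_L$. Since $|\sum_x\partial_xV_s|=|\partial_sV_s|\le CL^{d-1}$, we also have $|Y_s|\le C(L^{d-1}+\#(\omega\cap W))$. The Cauchy--Schwarz inequality then gives $\nu_s(|Y_s-\sum_Qg_Q|)\le\eps_L$.

Apply Lemma \ref{lem:cov} to each $g_Q$, using \eqref{far} and the bound $\Theta(4n)\le Cn^2$ from \eqref{theta}. Each point belongs to at most $Cn^d$ of the cubes $j+Q_{4n}$, and these cubes lie in $W$. Hence
\[
|\Cov_{\nu_s}(f,Y_s)|\le\frac{Cn^{d+5}}L\int_W\!\rmd x\;\nu_s(D_xf)+\eps_L\;,
\]
which proves \eqref{claim}.

By \eqref{gainW} and \eqref{claim}, Lemma \ref{lem:comp} applies to the curve $t\mapsto\nu_{vt}$ with $v=c/L$. It also applies, with no error, to the constant curve $\nu_0$, which dominates the initial law. We may thus keep the source at rest for any time and then move it. For $t\ge CL^2$ and every test function, this gives
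\[
\bb E f(X_t)\le\nu_s(f)+\eps_L\qquad\text{for both $s=0$ and $s=5KL$}\;.
\]
For $s=5KL$, the set $U$ is disjoint from $Q_{2KL}$ except with probability $\eps_L$, by \eqref{confine}. Then \eqref{markov}, \eqref{dilute} and \eqref{small} give the bound on $\phi_L$ and the bound on clusters for blocks in $Q_{2KL}$. For all other blocks we use $s=0$ in the same way.
\qed

\appendix
\section{Equilibrium estimates}
\label{app:a}

The proof of Lemma \ref{lem:bd} is the random cluster argument of \cite{CCK,GH}. Parts (i) and (iii) of Lemma \ref{lem:static} are Peierls estimates. Part (ii) follows the iteration used for density estimates of phase boundaries, as in \cite{CC}.

\begin{proof}[Proof of Lemma \ref{lem:bd}]
Let $D'$ be a cube that contains a wide neighborhood of $D$, so that $3Q\subset D'$ for every block $Q$ that can be occupied. Take independent Poisson configurations $\omega$ in $D$ and $\xi$ in $D'$, both of intensity $\beta$, and condition on $\xi\cap H(\omega)=\emptyset$. Then $\omega$ has law $\pi_{\beta\id_D}$.

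Join two points of $\zeta:=\omega\cup\xi$ if their distance is less than one. Each component of $\zeta$ belongs entirely to $\omega$ or to $\xi$. So $\zeta$ has density proportional to $2^{k(\zeta)}$ with respect to $\mc P_{\beta\id_{D'}}$, where $k(\zeta)$ is the number of components contained in $D$. Adding a point decreases $k$ by at most $N_d$, the largest number of points in a unit ball at mutual distance at least one. Conditioning on $\zeta$ outside a set $A\subset D'$, we find
\begin{equation}
\label{void}
\bb P(\zeta\cap A=\emptyset)\le\exp\{-2^{-N_d}\beta|A|\}\;.
\end{equation}

Divide each block into equal cubic cells, of side depending only on $d$, such that points in touching cells are at distance less than one. Suppose that every cell of $3Q$ contains a point of $\zeta$. Then all points of $\zeta$ in $3Q$ lie in one component. If it belongs to $\omega$, all blocks of $3Q$ are occupied. If it belongs to $\xi$, then $Q$ is unoccupied. In neither case is $Q$ a boundary block. Hence, if $Q$ is a boundary block, $3Q$ contains an empty cell.

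The set $\Gamma$ contains at least $3^{-d}|\Gamma|$ blocks $Q$ whose cubes $3Q$ have disjoint interiors. Summing over the choice of an empty cell in each of them and using \eqref{void}, we obtain the lemma with $q=\min\{1,C_d\rme^{-\beta/C_d}\}^{3^{-d}}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:static}]
For a finite set of blocks $V$, let $\widehat V$ be the complement of the unbounded component of $\bb R^d\setminus V$. If $V$ is connected, its \emph{contour} $\gamma$ is the set of its blocks that meet $\partial\widehat V$. Since $\partial\widehat V$ is connected, so is $\gamma$. Moreover $V\subset\widehat\gamma$, and every block of $\gamma$ touches a block outside $V$.

Every line that meets $\widehat\gamma$ also meets $\gamma$. By projection and the Loomis--Whitney inequality,
\begin{equation}
\label{iso}
|\widehat\gamma|\le|\gamma|^{d/(d-1)}\;,\qquad|\widehat\gamma\cap W|\le R|\gamma|\quad\text{for each cube $W$ of side $R$}\;.
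\end{equation}
Here and throughout, cubes have sides parallel to the axes. There are at most $C_d^m$ connected sets $\gamma$ of $m$ blocks such that $\widehat\gamma$ contains a given block.

In (i) and (iii) the events are increasing. We may therefore assume that $a=\beta\id_D+\eta\id_W$, where $D\supset W$ is a large cube, with $\eta=1/R$ in (i). Put $\pi^0:=\pi_{\beta\id_D}$, $\pi^0_S:=\pi_{\beta\id_D,S}$, and $\rme^\lambda:=1+\eta/\beta$. Then $\pi_{a,S}$ is proportional to $\rme^{\lambda\#(\omega\cap W)}\pi^0_S$. By Poisson domination, for every bounded Borel set $A$,
\begin{equation}
\label{mgf}
\pi^0\big(\rme^{2\lambda\#(\omega\cap A)}\big)\le\rme^{3\eta|A|}\;.
\end{equation}

\smallskip\noindent
(i) Let $k=|\Sigma|$, and let $\Gamma(\omega)$ be the family of the contours of the components of $U=U_\Sigma$. These contours are disjoint. Each of their blocks belongs to $\Sigma$ or is a boundary block. Labeling each component by its first block in $\Sigma$, we see that there are at most $2^kC_d^m$ possible families with $m$ blocks in total.

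Fix such a family $\Gamma$. Let $E:=\{\Gamma(\omega)=\Gamma\}$, and let $\widehat\Gamma$ be the union of the sets $\widehat\gamma$, $\gamma\in\Gamma$. By \eqref{markov}, under $\pi^0_S$ the conditional law of $\omega\setminus U$ is dominated by $\pi^0_S$. So the conditional expectation of $\rme^{\lambda\#((\omega\setminus U)\cap W)}$ is at most the normalizing constant $\pi^0_S(\rme^{\lambda\#(\omega\cap W)})$. Also $\pi^0_S\le\rme^{\beta k}\pi^0$, and $U\subset\widehat\Gamma$ on $E$. Therefore
\[
\pi_{a,S}(E)\le\rme^{\beta k}\,\pi^0\big(\id_E\,\rme^{\lambda\#(\omega\cap\widehat\Gamma\cap W)}\big)\le\rme^{\beta k}\,q^{(m-k)/2}\,\rme^{3m/2}\;.
\]
The last step uses the Cauchy--Schwarz inequality, Lemma \ref{lem:bd}, \eqref{iso} and \eqref{mgf}. Summing over the families, for $q$ small, the probability that $m>Ck+u$ is at most $\rme^{-u}$. Since $|U|\le m^{d/(d-1)}$ by \eqref{iso}, statement (i) follows.

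\smallskip\noindent
(ii) For an integer $s\ge2L$, let $U_s:=U_\Sigma(\omega\cap Q_s)$, so that $U_s\subset U\cap Q_{s+1}$. Let $A_s$ be the set of blocks of $U_s$ that are not contained in $Q_{s-2}$. Put
\[
\omega_s:=\omega\cap Q_s\cap U_s\;,\qquad\omega':=\omega\setminus\omega_s\;.
\]
Let $G$ be the set defined before \eqref{markov}, with $U_s$ in place of $U$. Given $\omega_s$, the configuration $\omega'$ has the Gibbs law with source $S\cup H(\omega_s)\subset U_s$ and with the profile $a$ restricted to $G\cup Q_s^c$. Balls centered in this region can meet $U_s$ only outside $Q_{s-1}$. Hence the conditional law of $\omega'$ is dominated by $\pi_{a,A_s}$.

Consider a path in $U$ from $\Sigma$ to a block outside $U_s$. After its last visit to $U_s$, all its blocks are occupied by $\omega'$. The first of them touches $U_s$, so it is met by a ball centered outside $Q_s$. The preceding block thus belongs to $A_s$. This shows that the blocks of $U$ outside $U_s$ belong to $U_{A_s}(\omega')$. By (i), with probability at least $1-\rme^{-u}$,
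\begin{equation}
\label{ode0}
|U\setminus Q_{s+1}|^{(d-1)/d}\le C(|A_s|+u)\;.
\end{equation}

Let $s_i:=2L+3i$ and $y_i:=|U\setminus Q_{s_i+1}|$. Then $|A_{s_0}|\le CL^{d-1}$, and $|A_{s_i}|\le y_{i-1}-y_i$ for $i\ge1$. Suppose that \eqref{ode0} holds for $s_0,\dots,s_I$. Then
\[
y_0\le CL^d\;,\qquad y_i^{(d-1)/d}\le C_1(y_{i-1}-y_i+u)\quad(1\le i\le I)\;.
\]
If $y_I^{(d-1)/d}>2C_1u$, the same holds for all $i\le I$, as $y_i$ is decreasing. In that case $y_i\ge1$ and $y_{i-1}\ge y_i+y_i^{(d-1)/d}/(2C_1)$, which implies $y_{i-1}^{1/d}\ge y_i^{1/d}+c$. Hence $cI\le y_0^{1/d}\le CL$. Taking for $I$ a large enough multiple of $L$, we conclude that $y_I\le(2C_1u)^{d/(d-1)}$, except with probability $(I+1)\rme^{-u}$. This proves (ii).

\smallskip\noindent
(iii) For a connected set of blocks $\gamma$, put $w_\gamma:=|\widehat\gamma\cap Q_L|/L$. By \eqref{iso}, $w_\gamma\le2|\gamma|$. The contours of the clusters are disjoint and consist of boundary blocks, and $|O(\omega)\cap Q_L|/L$ is at most the sum of their $w_\gamma$. Write $\rme^{w_\gamma}=1+(\rme^{w_\gamma}-1)$ and expand the product over these contours. By Lemma \ref{lem:bd},
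\[
\log\pi^0\big(\rme^{|O(\omega)\cap Q_L|/L}\big)\le\sum_\gamma q^{|\gamma|}(\rme^{w_\gamma}-1)\le\frac{|Q_L|}L\sum_{m\ge1}(C_d\rme^2q)^m\le\frac{|Q_L|}{200L}\;.
\]
Hence $\pi^0(\phi_L\ge1/100)\le\exp\{-|Q_L|/(200L)\}$. Finally, $\pi_a\le\rme^{\lambda\#(\omega\cap W)}\pi^0$. The Cauchy--Schwarz inequality and \eqref{mgf} give (iii).
\end{proof}

\end{document}
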